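\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\lh}{\hat{\lambda}_2}
\newcommand{\oh}{\hat{\omega}_2}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tp}{{}^t\!}
\newcommand{\uk}{\mathbf{k}}
\newcommand{\uw}{\mathbf{w}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uz}{\mathbf{z}}

\begin{document}

\title[An interval of exponents of approximation]
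{An interval of exponents of approximation for a real number and its square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lh(\xi)$ be the uniform exponent of simultaneous rational
approximation to $\xi$ and $\xi^2$, and let $\oh(\xi)$ be the dual
exponent. D.~Roy proved that the values of $\oh$ at transcendental
numbers are dense in $[2,(3+\sqrt5)/2]$, and A.~Po\"els showed that they
do not fill this interval. We prove that they fill
$[2,(7-\sqrt5)/2]$, and that they form a set of positive Hausdorff
dimension in every subinterval of $[2,(5+\sqrt5)/3]$. In particular,
$\lh$ takes every value between $1/2$ and $(15-\sqrt5)/22=0.5801\dots$
\end{abstract}

\maketitle

\section{Introduction}

Given a real number $\xi$, put $\Xi=(1,\xi,\xi^2)$. The exponents
$\lh(\xi)$ and $\oh(\xi)$ of Bugeaud and Laurent \cite{BL} are the
suprema of the numbers $\lambda$ and $\omega$ for which the respective
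systems
\[
 0<\|\ux\|\le X,\ \ \|\ux\wedge\Xi\|\le X^{-\lambda}
 \qquad\text{and}\qquad
 0<\|\ux\|\le X,\ \ |\langle\ux,\Xi\rangle|\le X^{-\omega}
\]
have a solution $\ux\in\bZ^3$ for every large $X$. Write
$\gamma=(1+\sqrt5)/2$. When $[\bQ(\xi):\bQ]>2$, we have
\begin{equation}\label{jarnik}
 \lh(\xi)=1-1/\oh(\xi)
 \quad\text{and}\quad
 2\le\oh(\xi)\le\gamma^2,
\end{equation}
by results of Jarn\'{\i}k \cite{Ja} and of Davenport and Schmidt
\cite{DS} (see also \cite{AR}). The value $2$ is taken at almost all
numbers and, by the subspace theorem, at all algebraic numbers of degree
at least $3$. Let $\Sigma$ denote the set of values of $\oh$ at
transcendental numbers.

Roy proved in \cite{Ro} that $\Sigma$ is dense in $[2,\gamma^2]$, using
countably many numbers built from Fibonacci sequences of matrices with
growing determinants. Bugeaud and Laurent \cite{BL} had shown that the
Sturmian continued fraction of slope $[0;s_1,s_2,\dots]$ has
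$\oh=2+\sigma$, where $\sigma=\liminf\,[0;s_k,\dots,s_1]$. These values
form a nowhere dense set \cite{Ca}. Po\"els \cite{Pa,Pb} united the two
constructions in a class of numbers for which
\begin{equation}\label{poels}
 \oh(\xi)=1+(1-\delta)(1+\sigma),
\end{equation}
where $\delta$ measures the growth of the determinants. He also proved
in \cite{Pb} that $\Sigma$ is countable near $\gamma^2$. Thus $\Sigma$
is not the whole of $[2,\gamma^2]$. We show that it contains an initial
segment whose length is the fraction $1/\gamma$ of the total.

\begin{maintheorem}
The set $\Sigma$ contains the interval
\[
 [2,\,2+\gamma^{-2}]=[2,\,(7-\sqrt5)/2]=[2,\,2.3819\dots].
\]
Moreover, it has positive Hausdorff dimension in every open subinterval
of $[2,(5+\sqrt5)/3]=[2,\,2.4120\dots]$.
\end{maintheorem}

Through \eqref{jarnik}, this translates as follows.

\begin{maincorollary}
The values of $\lh$ at transcendental numbers fill the interval
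$[1/2,(15-\sqrt5)/22]$, and have positive Hausdorff dimension in every
open subinterval of $[1/2,(5+3\sqrt5)/20]$.
\end{maincorollary}

In \eqref{poels}, the number $\delta$ depends on the sequence $(s_k)$
read forwards and $\sigma$ depends on it read backwards. To prescribe
$\oh$, one must therefore make two Cantor sets meet. When $\sigma$ is
close to $\gamma^{-2}$, the sequences at our disposal are essentially
those made of the blocks $2$ and $11$. Both sets then have dimension
about $0.38$, which is too small. We remedy this by occasionally applying
a substitution which is not Sturmian. A congruence makes it harmless for
the exponent, and its effect fades at half the Sturmian rate. This
doubles the dimension of the backward set, which becomes a projection
of a planar limit set. Sections \ref{sec:formula} and \ref{sec:moves}
contain the arithmetic. Sections \ref{sec:pencils} to \ref{sec:rec}
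show that the two sets meet in a stable way, and the theorem is deduced
in \S\ref{sec:proof}.

Several ideas are borrowed. The parameter $\delta$ comes from \cite{Ro},
and non-Sturmian palindromic recurrences were studied by Fischler
\cite{Fi}. Prescribing a lower limit by inserting longer and longer
words goes back to the work of Hall \cite{Ha}, and recurrent compact
sets are due to Moreira and Yoccoz \cite{MY}. The cancellation argument
of \S\ref{sec:equi} adapts the method of Dolgopyat \cite{Do}. Rational
points play there the same role as in \cite{BFLM} and \cite{BH}. A
related jump in the dimension of limit sets occurs in \cite{LPX}.

We do not determine the supremum of the numbers $\omega$ with
$[2,\omega]\subset\Sigma$. The bound $2+\gamma^{-2}$ is the exponent
produced by an isolated partial quotient $2$, which our construction
cannot avoid, but we have no proof that it is optimal.

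\section{Notation and a formula for the exponents}\label{sec:formula}

Vectors and matrices carry the maximum norm. We identify
$(x_0,x_1,x_2)$ with the symmetric matrix
$\left(\begin{smallmatrix}x_0&x_1\\x_1&x_2\end{smallmatrix}\right)$. A
$2\times2$ matrix $M$ acts on the projective line by
$M(r)=(M_{11}r+M_{12})/(M_{21}r+M_{22})$. For a matrix $\uw$, put
\[
 \uz(\uw)=(-w_{21},\,w_{11}-w_{22},\,w_{12}).
\]
If $\uy$ is symmetric, then $\uw\uy$ is symmetric exactly when
$\langle\uz(\uw),\uy\rangle=0$. If $\uw$ is integral, we denote by
$m(\uw)$ the greatest common divisor of the coordinates of $\uz(\uw)$.
It is the largest modulus for which $\uw$ is scalar. Finally, we write
$L(\ux)=\|\ux\wedge\Xi\|$.

\begin{lemma}\label{lem:formula}
Let $\xi\in\bR$ and $0\le\delta<1/3$. Let $(\uy_k)$ be primitive points
of $\bZ^3$ of strictly increasing norms with
$L(\uy_k)=\|\uy_k\|^{-1+\delta+o(1)}$. Let $H_k$ be the norm of a
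primitive point $\uz_k$ orthogonal to $\uy_k$ and $\uy_{k+1}$, and put
\[
 \rho^*=\liminf_{k\to\infty}\frac{\log\|\uy_k\|}{\log H_k},
 \qquad \rho=(1-\delta)\rho^*.
\]
If $\rho^*\le3/2$ and $\rho>1$, then $\xi$ is transcendental and
$\oh(\xi)=1+\rho$.
\end{lemma}

\begin{proof}
A non-zero integer point orthogonal to $\Xi$ would be orthogonal to
$\uy_k$ for all large $k$, and $H_k$ would be bounded. So
$[\bQ(\xi):\bQ]>2$, and it suffices to prove that
$\lh(\xi)=\rho/(1+\rho)$. Put $L_k=L(\uy_k)$.

Let $0<\lambda<\rho/(1+\rho)$ and $\|\uy_k\|\le X<\|\uy_{k+1}\|$ with
$k$ large, so that $L_k\le(H_k/L_k)^{-\lambda}$. If $X\le H_k/L_k$, then
$L_k\le X^{-\lambda}$. Otherwise, Minkowski's theorem in the lattice
$\uz_k^\perp\cap\bZ^3$ gives a point $\ux\ne0$ of norm $O(X)$ at
distance $O(H_k/X)$ from $\bR\uy_{k+1}$. It satisfies
$L(\ux)\ll H_k/X+L_{k+1}\ll X^{-\lambda}$, because
$\lambda<1-\delta$. Hence $\lh(\xi)\ge\lambda$.

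Along a subsequence realizing $\rho^*$, we have
$\|\uy_k\|L_k=o(H_k)$. Suppose that $\ux\in\bZ^3$ satisfies
$\|\ux\|\le\epsilon H_k/L_k$ and $L(\ux)<L_k$, with $\epsilon>0$ small
and fixed. From
$|\langle\uz_k,\Xi\rangle|\ll H_kL_{k+1}/\|\uy_{k+1}\|$ and
$H_k\le\|\uy_{k+1}\|L_k^{1+o(1)}$, we get
$|\langle\uz_k,\ux\rangle|\le H_kL_k^{1+o(1)}<1$ for large $k$. So
$\ux\wedge\uy_k$ is an integer multiple of $\uz_k$, of norm less than
$H_k$. Then $\ux$ is a multiple of $\uy_k$, and so $\ux=0$. This gives
$\lh(\xi)\le\rho/(1+\rho)$.
\end{proof}

\section{Three moves on pairs of matrices}\label{sec:moves}

Let $\eta>0$ be small, and let $\cM$ be the semigroup generated by
\[
 A_0=\begin{pmatrix}e_1&f_1\\f_1&0\end{pmatrix}^2
 \quad\text{and}\quad
 B_0=\begin{pmatrix}e_2&f_2\\f_2&0\end{pmatrix}^2,
\]
where each $e_i>0$ is odd, each $f_i\ge2$ is a power of $2$, and the
ratios $f_i/e_i$ are distinct and at most $\eta$. Every $\uw\in\cM$ is
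congruent to $\operatorname{diag}(1,0)$ modulo $2$, and its determinant
is a power of $4$. So $\uw$ is primitive, $m(\uw)$ is odd, and the
\emph{normalized} matrix $\uw/\sqrt{\det\uw}$ lies in $\SL_2(\bZ[1/2])$.
The generators act on the slope $t\ge0$ of a column $\tp(1,t)$ by
$\eta$-Lipschitz maps with values in $[0,\eta]$. If $\chi(\uw)$ denotes
the logarithm of the spectral radius, it follows that
$\|\uw\|=w_{11}\asymp\|\uz(\uw)\|\asymp\tr\uw\asymp e^{\chi(\uw)}$.

We define three \emph{moves}, which send a triple $(A,B,\uy)$ to
\[
 F:(B,BA,B\uy),\qquad S:(B,B^2A,B^2\uy),\qquad
 T:(B,BA^2B^{-1}A^2,B\uy).
\]
The first two are Sturmian. A sequence of moves is \emph{admissible} if
each $T$ comes right after two moves $F$. Starting from $(A_0,B_0,I)$,
such a sequence produces triples $(A_k,B_k,\uy_k)$. We put
$\kappa(A,B)=\det(AB-BA)/\det(AB)$.

\begin{lemma}\label{lem:algebra}
For an admissible sequence, the following hold.
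\begin{itemize}
\item[(a)] $A_k,B_k\in\cM$, and $\uy_k$, $A_k\uy_k$, $B_k\uy_k$ are
symmetric.
\item[(b)] If the $k$-th move is $T$, then $\tr A_{k-1}$ divides
$m(B_k)$.
\item[(c)] The number $\kappa(A_k,B_k)$ is positive. It is unchanged by
$F$ and $S$, and $T$ multiplies it by at least $(\tr A)^2/\det A$.
\end{itemize}
\end{lemma}

\begin{proof}
If $(A,B)$ comes from $(A',B')$ by two moves $F$, then $A^2=BA'$, and so
$BA^2B^{-1}A^2=B^2A'^2\in\cM$. If $\uy$, $A\uy$ and $B\uy$ are
symmetric, so is $W\uy$ for each palindrome $W$ in $A^{\pm1}$ and
$B^{\pm1}$. This gives (a) by induction. Modulo the odd integer $\tr A$,
the matrix $A^2$ is scalar and $B$ is invertible, whence (b).

The matrix $A_0B_0-B_0A_0$ is antisymmetric and non-zero, so
$\kappa(A_0,B_0)>0$. The moves $F$ and $S$ multiply $AB-BA$ by $-B$ and
$-B^2$. For $A,B\in\SL_2(\bC)$, the Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
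 BA^2B^{-1}A^2=B(sA^2-B)=\tr(A)\,(sBA-s'B)+I,
\end{equation}
where $s'=\tr(AB^{-1})$ and $s=\tr(A^2B^{-1})=s'\tr A-\tr B$. So $T$
multiplies $\kappa$ by $(s\tr A)^2$. For our normalized matrices we have
$s=\tr A'\ge2$, and (c) follows.
\end{proof}

By (a), the number $H_k$ of Lemma \ref{lem:formula} is
$\|\uz(B_k)\|/m(B_k)$. To follow the growth of the sequence, we identify
the moves with the matrices
\[
 F=\begin{pmatrix}0&1&0\\1&1&0\\0&0&1\end{pmatrix},\quad
 S=\begin{pmatrix}0&1&0\\1&2&0\\0&0&1\end{pmatrix},\quad
 T=\begin{pmatrix}0&1&0\\4&0&0\\3&-1&1\end{pmatrix}.
\]
In a product of moves, the rightmost one is performed first. For a
matrix $u=\left(\begin{smallmatrix}M&0\\\tau&1\end{smallmatrix}\right)$
with a $2\times2$ block $M=M(u)$, and a point $x=(r,z)$, we put
\[
 q_u(x)=M_{21}r+M_{22},\qquad
 ux=\bigl(M(r),\,(z+\tau_1r+\tau_2)/q_u(x)\bigr).
\]
This is the projective action of $u$ on $\tp(r,1,z)$. We also put
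$X=[0,1]\times[-2,2]$ and $\varrho(x)=1+r-z$.

Let $u_k$ be the $k$-th move, let $V_k=\tp M(u_1)\cdots\tp M(u_k)$, and
define
\begin{gather*}
 D_k=\begin{pmatrix}\chi(A_k)-\log\det A_k&\chi(B_k)-\log\det B_k\\
 \chi(A_k)&\chi(B_k)\end{pmatrix},\\
 x_k=\Bigl(\frac{\chi(A_k)}{\chi(B_k)},\
 \frac{\chi(A_k)+\chi(B_k)-\log\|\uy_k\|}{\chi(B_k)}\Bigr).
\end{gather*}
If $u_k\ne T$, put $\varrho_k=\varrho(x_k)$ and $m_k=m(B_k)$. If
$u_k=T$, put $\varrho_k=\frac43\varrho(x_k)$ and
$m_k=m(B_k)/\tr A_{k-1}$. We call $\varrho_k$ the \emph{value} of the
$k$-th move.

\begin{proposition}\label{prop:growth}
For an infinite admissible sequence, the following hold.
\begin{itemize}
\item[(a)] $\|D_kV_k^{-1}-D_{k-1}V_{k-1}^{-1}\|\le(c_0\eta^{1/3})^k$
with an absolute constant $c_0$. In particular, $D_kV_k^{-1}$ has a
limit $D_\infty$.
\item[(b)] The intervals $V_k([0,\infty])$ shrink to a point $y_\infty$,
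and the intervals $D_k([0,\infty])$ tend to
$1-\delta:=D_\infty(y_\infty)$. There exists $\xi\in\bR$ with
$L(\uy_k)=\|\uy_k\|^{-1+\delta+o(1)}$.
\item[(c)] For large $k$, we have $x_k\in X$ and $x_k=u_kx_{k-1}+o(1)$.
\item[(d)] $\log\|\uy_k\|/\log H_k\ge\varrho_k+o(1)$, with equality
along any subsequence on which $m_k=\|B_k\|^{o(1)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the image under $\uy_k$ of the cone of columns with slope in
$[0,\eta]$. Its slopes fill an interval of length at most $\eta^{k+1}$.
It is stable under $A_k$ and $B_k$, because
$A_k\uy_k=\uy_k\,\tp A_k$ and $B_k\uy_k=\uy_k\,\tp B_k$. On this cone,
each of these matrices multiplies the first coordinate by its spectral
radius, up to a factor $1+O(\eta^{k+1})$. So $\chi$ is additive, up to
$O(\eta^{k+1})$, on products of boundedly many factors $A_k$ and $B_k$.
We use this with the index $k-1$, or with $k-3$ when $u_k=T$, and get
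$D_k=D_{k-1}\,\tp M(u_k)+O(\eta^{k/3})$. This gives (a).

The intervals $V_k([0,\infty])$ are nested. They shrink to a point
because positive matrices from a finite set occur infinitely often as
factors. Since $\eta$ is small, $D_\infty$ has positive entries, and the
assertion on $D_k$ follows. As $\uy_k$ is a product of matrices $B_i$,
each repeated at most twice, we deduce that
$\det\uy_k=\|\uy_k\|^{\delta+o(1)}$. The above cones are nested, and
their common slope $\xi$ satisfies $L(\uy_k)\asymp\det\uy_k/\|\uy_k\|$.
This proves (b).

Up to $O(1)$, each move acts by its matrix on the column with entries
$\chi(A)$, $\chi(B)$ and $\chi(A)+\chi(B)-\log\|\uy\|$. The second entry
grows exponentially. The third decreases by at most $O(1)$ at each move,
since $3\chi(A)\ge\chi(B)$ before a move $T$. This gives (c). Finally,
$\log(m_kH_k)$ is equal to $\chi(B_k)+O(1)$ if $u_k\ne T$, and to
$\frac34\chi(B_k)+O(1)$ if $u_k=T$. This gives (d).
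\end{proof}

The integer $m_k$ may be large by accident. A long run of moves $F$
prevents this for a while.

\begin{proposition}\label{prop:content}
Let $h$ be a non-empty finite sequence of moves which is admissible
after two moves $F$, and let $\epsilon>0$. There exist $j_0$ and
$\kappa_0$ with the following property. If $\kappa(A_l,B_l)\ge\kappa_0$
and if the index $k$ is reached from $l$ by $j\ge j_0$ moves $F$
followed by $h$, then $m_k\le\|B_k\|^\epsilon$.
\end{proposition}

\begin{proof}
Let $h$ act on pairs $(A,B)\in\SL_2(\bC)^2$, and let $W$ be the second
matrix of the result. Put $\uz_h=\uz(W)$, except that we remove the
factor $\tr A$ given by \eqref{CH} when $h$ ends with $T$. A pair with
$\kappa\neq0$ is determined up to conjugation by
$(t_1,t_2,t_3)=(\tr A,\tr B,\tr AB)$. The moves and $\kappa$ are
polynomial in these coordinates. We claim that the pairs with
$\kappa\ne0$ and $\uz_h=0$ lie on an algebraic curve in $\bC^3$.

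For such a pair, $W=\pm I$, so the final value of $\kappa$ is $0$. Let
$(A,B)$ be the last pair on the way with $\kappa\ne0$. The next move is
$T$, and $s\tr A=0$. If this move ends $h$, then $sBA-s'B$ is scalar,
which forces $s=s'=\tr B=0$. Otherwise the next pair is $(B,I)$ or
$(B,-B^2)$, and $W=\pm B^e$ for a bounded integer $e\ge1$. In both
cases $\tr B$ lies in a finite set and $s\tr A=0$, so $(A,B)$ lies on a
curve. The earlier moves are finite-to-one. Indeed, $F$ and $S$ are
invertible, and $T$ is undone by extracting square roots of
$(A^2B^{-1})^2$ and of $A^2$, which are not scalar as long as
$\kappa\ne0$ after the move. The claim follows.

Hence there is a non-zero $R\in\bZ[t,\kappa]$, of degree $d\ge1$ in $t$,
such that the three functions $R(t_\nu,\kappa)$ vanish wherever $\uz_h$
does. By the Nullstellensatz, we may assume that they lie in the ideal
of $\bZ[\SL_2\times\SL_2]$ generated by the coordinates of $\uz_h$. Fix
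a large $i$. The trace $t$ of the second matrix of $F^{-i}(A,B)$ belongs
to $\bZ[t_1,t_2,t_3]$. Modulo the $R(t_\nu,\kappa)$, the ring
$\bQ(\kappa)[t_1,t_2,t_3]$, with $\kappa$ an indeterminate, has
dimension $d^3$. So our ideal contains $R_i(t,\kappa)$ for some non-zero
integer polynomial $R_i$ of degree at most $d^3$ in $t$. We choose
$\kappa_0$ so that $R_i(\cdot,\kappa)\ne0$ for $\kappa\ge\kappa_0$.

Apply this to the normalized pair of index $l+j$, and put
$Y=\|A_l\|\|B_l\|$. Then $\kappa\in\bZ[1/2]$ has height $Y^{O(1)}$. The
number $t\in\bZ[1/2]$ has height comparable to $\|B_{l+j-i}\|$, whose
logarithm is of order $\gamma^{j-i}\log Y$. For large $j$, this is too
large for $t$ to be a root of $R_i(\cdot,\kappa)$. As the odd integer
$m_k$ divides the numerator of $R_i(t,\kappa)$, we obtain
\[
 \log m_k\le d^3\log\|B_{l+j-i}\|+O_i(\log Y)\le\epsilon\log\|B_k\|,
\]
provided that $i$, and then $j$, are large enough.
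\end{proof}

\section{Pencils of lines and counting functions}\label{sec:pencils}

Fix a large even integer $b$ and then a much larger integer $p$. Let
$\cW$ consist of the $2^{p-1}$ products of $p$ factors $S$ or $F^2$ in
which $S$ occurs an odd number of times. With
$J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\oplus(1)$,
we define three alphabets:
\begin{gather*}
 \cA=\{F^bTF^bwF^b\,;\,w\in\cW\},\qquad
 \cA^*=\{Ju^{-1}J^{-1}\,;\,u\in\cA\},\\
 \cB=\{M(F^bwF^b)\,;\,w\in\cW\}.
\end{gather*}
Note that $M(Ju^{-1}J^{-1})=\tp M(u)/4$. The maps $M(S)$ and $M(F^2)$
send $[1/3,2/3]$ to disjoint subintervals. So, within each alphabet, the
$2\times2$ matrices map $[0,\infty]$ to disjoint subintervals of
$(0,1)$, and so do their transposes. We call this \emph{separation}. The
letters of $\cA$ and $\cA^*$ map $X$ into itself, because $F^b$
contracts bounded sets strongly towards $x^*=(1/\gamma,0)$.

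The \emph{size} of a word $u$ on $\cA$ or $\cA^*$ is
$|u|=\log M(u)_{22}$. It satisfies
\begin{equation}\label{size}
 |uu'|=|u|+|u'|+\log\bigl(1+\tp M(u)(0)\,M(u')(0)\bigr).
\end{equation}
Each letter has size between $p\log2$ and $2p\log\gamma+O_b(1)$. So
$\det M(u)$, its inverse and a common denominator of the entries of $u$
are at most $e^{|u|/100}$. The entries of $u$ are $O(e^{|u|})$, because
$uX\subset X$. The same fact for the inverse word shows that its
$2\times2$ minors are $O(e^{|u|})$. Hence $u$ has Lipschitz constant
$O(e^{-|u|})$ on $X$. The coordinate $r$ is contracted twice as fast:
\begin{equation}\label{fast}
 e^{-2.01|u|}\ll|M(u)'(r)|\ll e^{-1.99|u|}\qquad(0\le r\le1).
\end{equation}
For a word $v$ on $\cB$, we put $|v|=\log(v_{22}^2/|\det v|)$. A formula
like \eqref{size} holds, and $|v'(y)|\asymp e^{-|v|}$ on $[0,1]$.

A \emph{pencil} is a function on $X\times[0,1]$ of the form
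\[
 c(x,y)=z+\ell_1r+\ell_2+\lambda y\,\frac{1+\mu r}{1+\mu'y}
 \qquad(0\le\mu,\mu'\le1).
\]
A direct computation shows that
\[
 c^{u,v}(x,y)=q_u(x)\,c(ux,vy)
\]
is again a pencil. Its parameters $\mu$ and $\mu'$ are $\tp M(u)(\mu)$
and $\tp v(\mu')$, and $|\lambda|$ is multiplied by a factor of order
$e^{|u|-|v|}$. When $\lambda=0$, we identify $c$ with the point
$\ell=(\ell_1,\ell_2)$, and with the line $c=0$. Then $u$ acts by the
affine map $\ell u=\ell M+\tau$. We treat two settings together.

\smallskip
\noindent\emph{Setting I.} We are given non-empty subsets $\cA_i$
$(i\in\bZ)$, all of $\cA$ or all of $\cA^*$. The words $u$ are those of
$\cA_i\cA_{i+1}\cdots$, and all estimates are uniform in the starting
position $i$. We take $\lambda=0$, omit $v$ and $y$, and put $\alpha=0$.
There are $O(e^n)$ words of size $n+O(1)$. Inverting the letters and
reversing their order gives the \emph{inverse system}.

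\smallskip
\noindent\emph{Setting II.} The word $u$ runs through the monoid
$\Gamma$ generated by a subset of $\cA^P$ for some $P\ge1$, and $v$ runs
through the monoid $\Gamma'$ generated by $\cB$. As sizes are additive
up to $O(1)$, the numbers of such words of size at most $n$ are of
order $e^{dn}$ and $e^{d'n}$ for some $d$ and $d'$. We put
$\alpha=d+d'-1$ and assume that $\alpha>0$.

\smallskip
Let $\cP(C)$ be the compact set of pencils with $\|\ell\|\le C$ and, in
Setting II, with $1/C\le|\lambda|\le C$. On it, the distance between
parameters is comparable to the Lipschitz norm of the difference.

A pair $(u,v)$ has \emph{level} $n$ if $|u|$ and $|v|$ are $n+O(1)$. It
is \emph{live} for $c\in\cP(C)$ if moreover $c(ux,vy)=O(e^{-n})$ at some
point. This bound then holds at every point, and $c^{u,v}\in\cP(O(1))$.
Its prefixes of any lower level are live, and $u$ determines $v$ up to
$O(1)$ choices. A word is \emph{stopped at $n$} if it has size at least
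$n$ and its proper prefixes do not. Let $N_n(c)$ be the number of pairs
of words stopped at $n$ with $|c(ux,vy)|\le e^{-n}$ at some point.

\begin{lemma}\label{lem:normal}
There is a constant $C_0$ such that, for each $C$ and each
$c\in\cP(C)$, all live pairs of large level extend one of $O(1)$ pairs
$(u,v)$ of non-empty words of bounded size with $c^{u,v}\in\cP(C_0-1)$.
\end{lemma}

\begin{proof}
Stop $u$ at a size which is large in terms of $C$, and stop $v$ as soon
as the new $|\lambda|$ is at most $1$. By \eqref{fast}, the oscillation
of $c(ux,vy)$ is then $O(e^{-|u|})$, with a constant independent of $C$.
This function also takes a value close to $0$.
\end{proof}

Consequently, the exponent
\[
 a=\limsup_{n\to\infty}\frac1n\log\max_{c\in\cP(C)}N_n(c)
\]
does not depend on $C\ge C_0$, and there are at most $e^{an+o(n)}$ live
pairs of level $n$, whatever the implied constants. We have
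$a\ge\alpha$, as one sees in Setting II by averaging over $\ell_2$. By
cutting at level $n-\log K$, we deduce that, for any $(x,y)$ and any
$K\ge1$,
\begin{equation}\label{trivial}
 \#\{(u,v)\text{ of level }n\,;\,|c(ux,vy)|\le Ke^{-n}\}
 \le Ke^{an+o(n)}.
\end{equation}
In Setting I, we denote by $a^*$ the exponent of the inverse system. In
Setting II, we denote by $a_1$ the exponent obtained from $\Gamma$ alone
with $\lambda=0$.

\begin{lemma}\label{lem:spread}
Suppose that $a>0$ in Setting I, or that $a>a_1$ in Setting II. There is
$\beta>0$ such that the following holds for large $n$. Let $c\in\cP(C)$,
and let $Q(r,y)\ne0$ be a polynomial of degree at most $1$ in $r$ and at
most $2$ in $y$. Then at most $e^{(a-\beta)n}$ live pairs of level $n$
have $|Q|\le e^{-n/2}\|Q\|$ at some point of $uX\times v([0,1])$.
\end{lemma}

\begin{proof}
Assume that $\|Q\|=1$, and put $\epsilon_0=e^{-n/2}$ and
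$\epsilon_{j+1}=\epsilon_j^{1/4}$. At the point in question, let $k\le2$
be maximal such that $|\partial_y^jQ|\le\epsilon_j$ for all $j\le k$.

If $k=2$, as is always the case in Setting I, then $r$ lies in a fixed
interval of length $O(\epsilon_2)$. By \eqref{fast} and separation,
there are $O(1)$ choices for the prefix of level
$i=\frac13\log(1/\epsilon_2)$. This leaves at most $e^{a(n-i)+o(n)}$
pairs.

If $k<2$, fix the prefix of level $i=\frac35\log(1/\epsilon_k)$. By
\eqref{fast}, it determines $r$ up to $O(\epsilon_k)$. Since
$|\partial_y^kQ|\le\epsilon_k$ and
$|\partial_y^{k+1}Q|>\epsilon_k^{1/4}$, the number $y$ then lies in one
of $O(1)$ intervals of length $\epsilon_k^{3/4}=e^{-5i/4}$. So there are
$O(1)$ choices for $v$ up to level $5i/4$, and at most
$e^{a_1i/4+o(n)}$ choices for $u$. This leaves at most
$e^{an-(a-a_1)i/4+o(n)}$ pairs.
\end{proof}

We say that $\ell\in\bR^2$ is \emph{$n$-generic} if it is at distance at
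least $e^{-3n/4}$ from every rational point of denominator at most
$e^{n/4}$.

\begin{lemma}\label{lem:closing}
In Setting I, let $\ell$ be $n$-generic with $n$ large. A ball of radius
$e^{-0.89n}$ contains $\ell u$ for only $O(n^2)$ words $u$ of size at
most $n/10+O(1)$.
\end{lemma}

\begin{proof}
Consider the columns of the differences $M(u)-M(u')$ for such words. If
two of them are independent, then $\ell$ solves, up to $2e^{-0.89n}$, an
invertible linear system whose coefficients are $O(e^{n/10})$ and have a
common denominator $O(e^{n/1000})$. So $\ell$ is within $e^{-0.78n}$ of
a rational point of denominator at most $e^{0.21n}$, which is excluded.
Hence there is a row $\uk\ne0$ such that $\uk M(u)$ is the same for all
these words.

Let $M_1,M_2,\dots$ be the blocks of the letters of $u$, and put
$\uk_i=\uk M_1\cdots M_i$. If the entries of $\uk_i$ have opposite
signs, then the linear form $\uk_{i-1}$ vanishes at a point of
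$M_i([0,\infty])$, and so it determines $M_i$. If not, the same is true
for each $j>i$, and the ratio of the entries of $\uk_j$ lies in
$\tp M_j([0,\infty])$, so $\uk_j$ determines $M_j$. Therefore $u$ is
determined by its number of letters, the place where the signs change,
and the letter at that place.
\end{proof}

\section{An equidistribution estimate}\label{sec:equi}

Fix a Lipschitz function $g\ge0$ with compact support in $[0,\infty)$,
equal to $1$ on a sufficiently long interval. Given a pencil $c$, a
level $n$ and a base point $(x_0,y_0)\in X\times[0,1]$, let $\nu$ be the
measure on $\bR$ to which each pair $(u,v)$ contributes the mass
$g(|u|-n)g(|v|-n)$ at the point $e^nc(ux_0,vy_0)$.

\begin{proposition}\label{prop:equi}
Suppose that $a>0$ and $a\ge a^*$ in Setting I, or that $a>a_1$ in
Setting II. For each $C$, there is $\epsilon>0$ such that
\[
 K^{-1}\nu([-K,K])\le3K'^{-1}\nu([-K',K'])+e^{(a-\epsilon)n}
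\]
for all large $n$, all $K,K'\in[e^{-\epsilon n},e^{\epsilon n}]$, all
base points and all $c\in\cP(C)$, provided in Setting I that $c$ is
$n$-generic.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to an oscillating sum.}
Let $\Theta$ be an even real Schwartz function whose Fourier transform
is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Write
$\varphi_K(t)=K^{-1}\varphi(t/K)$ for any function $\varphi$, and put
$\psi=\Theta-\Theta_2$. Let $\cH$ be the real Hilbert space
$L^2((1+|s|)^{-6}ds)$. If $f\in\cH$ has its spectrum in
$\{1/2\le|\zeta|\le2\}$, then convolution with suitable Schwartz
functions shows that
\begin{equation}\label{bernstein}
 |f(s)|\ll(1+|s|)^3\|f\|,\qquad \|f'\|\ll\|f\|,\qquad
 \operatorname{dist}(f',\bR f)\gg\|f\|.
\end{equation}
For the last estimate, note that $i\zeta-t$ stays away from $0$ on this
spectrum when $t$ is real.

It suffices to find $\epsilon_0>0$ such that, for large $n$,
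\begin{equation}\label{goal}
 \Bigl\|\int\psi(t/K+\cdot)\,d\nu(t)\Bigr\|\le e^{(a-\epsilon_0)n}
 \qquad(|\log K|\le\epsilon_0n).
\end{equation}
Indeed, let $K_0=e^{\epsilon_0n}$, let $|\log K|\le\epsilon_0n/3$, and
let $\varphi$ be a Schwartz function with compact spectrum. Then
$\varphi_K$ is the sum of $\varphi_K*\Theta_{K_0}$ and of functions
$\varphi_K*\psi_{K_1}$ with $K_1=2^{-j}K_0\gg K$. By \eqref{trivial} and
\eqref{goal},
\[
 \int\varphi_K\,d\nu=\int\varphi(t)\,dt\int\Theta_{K_0}\,d\nu
 +O\bigl((K+K^{-1})e^{(a-\epsilon_0+o(1))n}\bigr).
\]
We apply this to a majorant of the indicator function of $[-1,1]$ with
integral $3$ and to a minorant with integral $1$. The proposition
follows with $\epsilon=\epsilon_0/3$.

So we suppose that, along a sequence $n\to\infty$ with $K=e^{o(n)}$, the
norm in \eqref{goal} is at least $e^{an-o(n)}$. We fix a small
$\theta>0$, and then a large $m\ge1/\theta$. Implied constants below do
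not depend on $\theta$, $m$ or $n$.

\smallskip
\emph{Step 2: a random path.}
We form a tree of depth $k=\lfloor(1-\theta)n/m\rfloor$, whose root is
the pair of empty words. A node $\omega=(u,v)$ of depth $i$ has
\emph{type}
$(e_1,e_2)=(\lfloor|u|-im\rfloor,\lfloor|v|-im\rfloor)$. Its children
are the pairs $(uu',vv')$ where the \emph{step} $(u',v')$ consists of
words stopped at $m-e_1$ and $m-e_2$. Thus types are bounded, and nodes
of depth $i$ have level $im$.

For a real function $\phi$ on $X\times[0,1]$, put
$\|\phi\|=\sup|\phi|+\operatorname{Lip}\phi$, and define
$\Phi(\omega,\phi)\in\cH$ as the sum
\[
 \sum_{u',v'}g(|uu'|-n)\,g(|vv'|-n)\,\phi(u'x_0,v'y_0)\,
 \psi\Bigl(\frac{e^n}{K}c(uu'x_0,vv'y_0)+\cdot\Bigr)
\]
over all continuations of $\omega$. Put
$\Phi(\omega)=\Phi(\omega,1)$ and
\[
 Z(\omega)=\max\Bigl\{\|\Phi(\omega)\|,\
 \tfrac14\sup_{\|\phi\|\le1}\|\Phi(\omega,\phi)\|\Bigr\},
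 \qquad Z^+(\omega)=\sum_{\omega'}Z(\omega'),
\]
where $\omega'$ runs through the children of $\omega$. When composed
with a step, $\phi$ becomes a constant plus a function of norm
$O(e^{-m}\|\phi\|)$. So the second term of the maximum is at most
$Z^+(\omega)/2$, and $Z(\omega)\le Z^+(\omega)$.

Starting from the root, move from $\omega$ to its child $\omega'$ with
probability $Z(\omega')/Z^+(\omega)$. By our assumption, the probability
of reaching $\omega$ is at most
\begin{equation}\label{prob}
 e^{-an+o(n)}Z(\omega)\prod_{\omega''}Z(\omega'')/Z^+(\omega''),
\end{equation}
where $\omega''$ runs through the strict ancestors of $\omega$. We have
$\|\psi(t+\cdot)\|\ll(1+|t|)^{-3}$. By \eqref{trivial}, the sum of $Z$
over the nodes of depth $k$ on which $|c|>e^{-km}$ is therefore at most
$e^{(a-\theta)n}$. So the path is live with probability $1-o(1)$.
Likewise, a live node of depth $i$ has
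$Z(\omega)\le e^{a(n-im)+o(n)}$. So each live path has probability at
most $e^{-akm+o(n)}$.

Let $C_1$ be a large constant, to be fixed in Step 4, and put
$\eta_1=e^{-(C_1+1)m}$ and $\eta_2=(\eta_1e^{-m})^2$. We call a live
node $\omega$ of depth $i<k$ \emph{good} if
\begin{itemize}
\item[(i)] $Z(\omega)\ge e^{a(n-im)-\theta^2n/2}$;
\item[(ii)] $Z(\omega)\ge(1-\eta_2)Z^+(\omega)$;
\item[(iii)] for each $Q$ as in Lemma \ref{lem:spread}, the steps
$(u',v')$ with $|Q|\le e^{-m/2}\|Q\|$ at $(u'x_0,v'y_0)$ have total
probability at most $1/2$.
\end{itemize}
By \eqref{prob}, with probability $1-o(1)$, condition (i) holds all
along the path and (ii) fails at most $\theta k$ times. At each live
node where (iii) fails, choose an offending $Q$ and mark the
corresponding steps. By Lemma \ref{lem:spread}, at most
$2^ke^{(a+\beta\theta/4)km}e^{-\beta\theta km}$ live paths have more
than $\theta k$ marked steps, if $m$ is large. These paths have total
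probability $o(1)$. The expected number of failures of (iii) is at most
twice the expected number of marked steps, hence at most
$(2\theta+o(1))k$. By Markov's inequality, there is thus a set $\Omega$
of live paths with
\begin{equation}\label{many}
 \#\Omega\ge e^{a(1-\theta)n-o(n)},
\end{equation}
each having at most $7\theta k$ nodes which are not good.

\smallskip
\emph{Step 3: good nodes repel each other.}
Put $j=\lceil2\theta^2n/m\rceil$. For live nodes $\omega=(u,v)$ and
$\tilde\omega=(\tilde u,\tilde v)$ of the same depth, define
\[
 \Delta=\frac{e^n}{K}\cdot\frac{c^{\tilde u,\tilde v}-c^{u,v}}{q_u}.
\]
We say that these nodes are \emph{matched} if they have the same type and
the same last $j$ steps, if $u$ and $\tilde u$ have the same number of
letters, if $|u|-|\tilde u|$ and $|v|-|\tilde v|$ are
$O(e^{-\theta^2n})$, and if $|\Delta|\le e^{-\theta n/2}$ at some point.
We claim that \emph{matched good nodes cannot satisfy
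$\eta_1\le\|\Delta\|\le e^{-m}$}.

Suppose that they do. The two nodes have the same continuations and the
same steps. Write $\omega'$ and $\tilde\omega'$ for the children given
by a step $(u',v')$, and put $\Delta_{\omega'}=\Delta(u'x_0,v'y_0)$. By
\eqref{size}, the weights in $\Phi(\omega)$ and $\Phi(\tilde\omega)$
agree up to $O(e^{-\theta^2n})$. We also have
$q_{\tilde u}/q_u=1+O(e^{-\theta^2n})$. So $\Phi(\tilde\omega')$ is
obtained from $\Phi(\omega')$ by adding $\Delta$ to the argument of
$\psi$, up to errors whose sum is $o(Z(\omega))$, by \eqref{trivial} and
(i). We expand $\psi$ in its Taylor series and use \eqref{bernstein}
together with the definition of $Z(\omega')$. With
$E=e^{-m}\|\Delta\|$, this gives
\begin{equation}\label{taylor}
 \sum_{\omega'}\bigl\|\Phi(\tilde\omega')-\Phi(\omega')
 -\Delta_{\omega'}\Phi(\omega')'\bigr\|\ll E\,Z^+(\omega).
\end{equation}

Let $f$ and $\tilde f$ be the unit vectors in the directions of
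$\Phi(\omega)$ and $\Phi(\tilde\omega)$. By (ii), we have
$Z(\omega)=\|\Phi(\omega)\|$, and the Cauchy--Schwarz inequality yields
\[
 \sum_{\omega'}\|\Phi(\omega')-Z(\omega')f\|
 \le\sqrt{2\eta_2}\,Z^+(\omega)\ll E\,Z^+(\omega).
\]
The same holds for $\tilde\omega$, and $Z^+(\tilde\omega)\ll
Z^+(\omega)$ by (ii) and \eqref{taylor}. Therefore
\[
 \sum_{\omega'}Z(\omega')
 \operatorname{dist}(f+\Delta_{\omega'}f',\,\bR\tilde f)
 \ll E\,Z^+(\omega).
\]
So this distance is $O(E)$ for a set of steps of probability greater
than $1/2$. By \eqref{bernstein}, there is a number $s_0$ such that
$\Delta_{\omega'}=s_0+O(E)$ for all these steps. Now
\[
 \Delta-s_0=\frac{Q(r,y)}
 {(1+\tp M(u)(0)\,r)(1+\mu'y)(1+\tilde\mu'y)},
\]
where $Q$ is as in Lemma \ref{lem:spread}. Since $\Delta$ nearly
vanishes somewhere, we have
$\|Q\|\gg\operatorname{Lip}\Delta\gg\|\Delta\|$. Thus
$|Q|\ll e^{-m}\|Q\|$ for these steps. This contradicts (iii) when $m$ is
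large, and the claim is proved.

\smallskip
\emph{Step 4: counting the paths backwards.}
For two paths, let $\Delta_i$ be the function attached to their nodes of
depth $i$. If the next step is the same for both, then $\Delta_{i+1}$ is
$\Delta_i$ composed with that step. Undoing a step is a map with
Lipschitz constant $e^{O(m)}$ on the parameters of the pencils. So we
may fix $C_1$ such that $\|\Delta_i\|\le e^{C_1m}\|\Delta_{i+1}\|$ in
this situation. At depth $i$, we cut the space of parameters into cubes
of side a small multiple of $\eta_1Ke^{im-n}$. We colour them
periodically with $e^{O(m)}$ colours, so that nodes of the same colour
have $\|\Delta_i\|<\eta_1$ or $\|\Delta_i\|>e^{-m}$.

The \emph{code} of a path in $\Omega$ consists of the following data:
the types of its nodes; the depths and colours of the nodes which are
not good; its last $j$ steps; and, for its last node $(u,v)$, the number
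of letters of $u$, together with $|u|$, $|v|$ and the parameters of
$c^{u,v}$ to precision $e^{-2\theta n}$. There are $e^{O(\theta n)}$
codes.

Suppose that two paths have the same code and the same steps after depth
$i-j$. By \eqref{size}, their nodes of depth at least $i$ are matched.
By descending induction from depth $k$, we find that
\begin{equation}\label{close}
 \|\Delta_i\|<\eta_1,
\end{equation}
using Step 3 at the good nodes and the colours at the others. Undoing
$j$ more steps, we see that their pencils at depth $i-j$ differ by at
most $Ke^{-\theta n+O(\theta^2n)}=o(1)$.

We now bound the number of possibilities for the step which ends at
depth $i-j$, given the code and the later steps. In Setting II, it is
$O(1)$, because by separation $\mu$ and $\mu'$ record the last letters
of $u$ and $v$. In Setting I, the inverse of this step is a live word of
the inverse system, of size at most $1.02m$, for a point which is known
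up to $o(1)$. So there are at most $e^{(1.02a^*+\theta)m}$
possibilities.

We proceed in this way down to $i=\lfloor n/(10m)\rfloor$. It remains to
choose the node of depth $i$. In Setting II, there are at most
$e^{an/10+o(n)}$ choices. In Setting I, there are $O(n^2)$ choices, by
\eqref{close} and Lemma \ref{lem:closing}. In both settings we obtain
$\#\Omega\le e^{(0.92a+O(\theta))n}$. For small $\theta$, this
contradicts \eqref{many}.
\end{proof}

By cutting words at level $n-l$, we get
$\nu([-e^l,e^l])\ll e^{(1+\alpha)l}N_{n-l}(c)$. The reverse estimate
holds for a window larger by a constant factor, in Setting II or when
$l=0$. So, under the hypotheses of Proposition \ref{prop:equi} and with
$l=\epsilon n/2$, we have
\begin{align}
 N_n(c)&\ll e^{\alpha l}N_{n-l}(c)+e^{(a-\epsilon)n},\label{up}\\
 e^{\alpha l}N_{n-l}(c)&\ll N_n(c)+e^{(a-\epsilon)n}
 \qquad\text{(in Setting II)}.\label{down}
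\end{align}

\section{Construction of a recurrent set}\label{sec:rec}

We first use Setting I to secure the hypothesis needed in Setting II.

\begin{proposition}\label{prop:slices}
In Setting II, one can choose $\Gamma$ so that $\alpha>a_1$.
\end{proposition}

\begin{proof}
We construct sets $\cA_i$, each equal to $\cA$ (a \emph{free} position)
or to a singleton, with at least $99\%$ of free positions in each
interval $[1,P]$. We require, for each integer $H\ge1$, that the
singletons spell periodically a word $w_H$ such that $\|\ell w_H\|>H$
for all rational points $\ell$ of norm and denominator at most $H$.

Suppose that $w_1,\dots,w_{H-1}$ have been placed. Consider the limit
set of the resulting periodic system, which consists of the points
$\lim u_1\cdots u_nx^*$ with $u_i\in\cA_i$. No line $\ell$ contains all
the limit points with a given prefix $u$. Indeed, the limit set which
starts at any position has at least two points. So $\ell uu'$ would
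depend only on the number of letters of $u'$. At each free position, the
point to which $w\in\cW$ is applied would then be $0$, because
$M(S^2)-M(F^4)$ is invertible. This cannot happen at two consecutive
free positions, since $T$ sends $0$ to $(3,-1)$.

Hence some limit point avoids the finitely many lines $\ell$ under
consideration. We take for $w_H$ a long prefix of this point, whose
length is a multiple of the period. We then choose a much larger
multiple as the new period, and impose $w_H$ at the end of each period.
This completes the construction.

We claim that $a=a^*=0$ for this system. If not, we work with the system
or its inverse, whichever has the larger exponent, so that Proposition
\ref{prop:equi} applies. Choose $C$ such that the orbit of a point of
$\cP(C_0)$ along a live word stays in $\cP(C)$. By \eqref{up}, there are
$\epsilon'\in(0,a)$ and $n_0$ such that
\begin{equation}\label{half}
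 \sum_{u}e^{-(a-\epsilon')|u|}\le1/2
\end{equation}
whenever $\ell\in\cP(C)$ is $n$-generic with $n\ge n_0$, the sum being
over the live words stopped at $n$.

Fix $H>\max\{C+1,e^{n_0/4}\}$ and a much larger integer $n_1$. Suppose
that $\ell\in\cP(C)$ is not $n$-generic for any integer
$n\in[n_0,n_1]$. Distinct rational points of denominators at most
$e^{n/4}$ and $e^{(n+1)/4}$ are more than $2e^{-3n/4}$ apart. So the
same rational point serves for all these $n$. It has denominator at most
$H$ and lies within $e^{-3n_1/4}$ of $\ell$. Because of $w_H$, such a
point $\ell$ can occur on the orbit along a live word only at a bounded
distance from one of its ends. (For the inverse system, read the orbit
backwards. The letters of $\cA$ are integral, so they do not increase
denominators.)

Therefore each live word is, apart from two bounded end pieces, a
product of words to which \eqref{half} applies. The sum of
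$e^{-(a-\epsilon')|u|}$ over all live words is thus uniformly bounded.
This contradicts the definition of $a$ and proves the claim.

Finally, let $\Gamma$ be generated by $\cA_1\cdots\cA_P$. By the claim,
$a_1$ tends to $0$ as $P\to\infty$. On the other hand, our bounds for
the sizes of the letters give
\[
 d+d'\ge\Bigl(0.99+\frac12\Bigr)\frac{\log2}{2\log\gamma}-O_b(1/p)>1.05.
\]
So $\alpha>a_1$ when $P$ is large.
\end{proof}

From now on we are in Setting II with this $\Gamma$. Since
$a\ge\alpha>a_1$, Proposition \ref{prop:equi} applies, and \eqref{up}
shows that $a=\alpha$. We call \emph{window} the identity matrix, or any
positive matrix $h$ such that $h$ and $\tp h$ map $[0,\infty]$ into
$(0,1)$ and $\det h\neq0$. Its size $|h|$ is defined as for the words of
$\Gamma'$.

\begin{proposition}\label{prop:rec}
For each large $C$, there are a compact set $\cR$ of pencils and an
arbitrarily large level $n_1$ with the following properties.
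\begin{itemize}
\item[(a)] If $c\in\cP(C)$ and $N_{n_1}(c)\ge e^{\alpha n_1}/C$, then
$c^{u,v}$ is interior to $\cR$ for some non-empty words $u\in\Gamma$ and
$v\in\Gamma'$.
\item[(b)] If $c\in\cR$ and $h$ is a window, then $c^{u,vhv'}$ is
interior to $\cR$ for some non-empty words $u\in\Gamma$ and
$v,v'\in\Gamma'$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\epsilon$ be given by Proposition \ref{prop:equi} for $\cP(C_0)$.
For a large $n_0$, the set
\[
 \cR=\{c\in\cP(C_0)\,;\,N_{n_0}(c)\ge e^{(\alpha-\epsilon/2)n_0}\}
\]
is compact. Put $n_1=n_0+C'$, with $C'$ large in terms of $C$. For $c$
as in (a), Lemma \ref{lem:normal} gives a pencil
$c^{u,v}\in\cP(C_0-1)$ which has $\gg_Ce^{\alpha n_0}$ pairs stopped at
$n_0$ on which it takes an absolute value strictly less than $e^{-n_0}$.
If $n_0$ is large, this pencil is interior to $\cR$. This proves (a).

Let $c\in\cR$. By \eqref{down} and induction, we have
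$N_n(c)\ge e^{(\alpha-\epsilon/2)n}$ for all $n$ of the form
$(1-\epsilon/2)^{-i}n_0$. For each fixed $K>0$ and all large such $n$,
Proposition \ref{prop:equi} then gives
\begin{equation}\label{flat}
 \nu([-K,K])\asymp KN_n(c)
\end{equation}
for every base point. Here and below, the implied constants do not
depend on $K$, $C$, $n_0$ or $h$.

Put $l=|h|$, and count the pairs $(u,v)$ with their weights in $\nu$.
Let $u'\in\Gamma$ be stopped at $l$, and let $u''\in\Gamma$ and
$v''\in\Gamma'$ be stopped at $n_1$. We sum \eqref{flat} over the base
points $(u'x_0,hy_0)$, with $K\asymp e^{-l}$. This shows that the live
pairs $(uu',vh)$ have total weight $\ll e^{(d-1)l}N_n(c)$. Their pencils
$c'=c^{uu',vh}$ lie in $\cP(O(1))$. Next we sum \eqref{flat} over the
base points $(u'u''x_0,hv''y_0)$, with $K$ a small multiple of
$e^{-l-n_1}$. This shows that the weighted sum of $N_{n_1}(c')$ over the
same pairs is $\gg e^{(d-1)l}e^{\alpha n_1}N_n(c)$. So
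$N_{n_1}(c')\gg e^{\alpha n_1}$ for one of them, and (b) follows from
(a).
\end{proof}

\section{Proof of the theorem}\label{sec:proof}

We begin with the values of the moves when the starting point is
$x^*=(1/\gamma,0)$. The maps $S$ and $F^2$ preserve the conditions
$r\le1/\gamma$ and $z=0$. So, in a product of such factors, each $S$ has
value at least $1+\gamma^{-2}$ and each $F$ has value at least $3/2$.
The move $T$ sends $\tp(1,\gamma,0)$ to $\tp(\gamma,4,3-\gamma)$. Its
value is $\gamma^3/3=1.412\dots$, and the moves $F$ which follow have
values $1.46\dots$, $1.44\dots$, and then more than $1.48$. Products of
$F$ and $S$ are uniformly Lipschitz on $X$, and $F^bX$ lies within
$O(\gamma^{-b})$ of $x^*$. By Proposition \ref{prop:growth} (c), these
bounds therefore hold up to $O(\gamma^{-b})+o(1)$ after any run of $b$
moves $F$.

We also note that the initial data can be chosen freely. Let $D^*$ be an
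invertible positive matrix with $D^*([0,\infty])\subset(2/3,1)$. For
each large $R$, we can choose the integers $e_i$ and $f_i$ of
\S\ref{sec:moves} so that
\begin{equation}\label{initial}
 D_0=RD^*+O(1),
\end{equation}
and then $\eta$ can be taken to tend to $0$ as $R\to\infty$.

\begin{proof}[Proof of the first assertion]
We know that $2\in\Sigma$. By \cite{BL}, we also have
$2+\gamma^{-2}\in\Sigma$: take $s_k=2$ when $k$ is a square and $s_k=1$
otherwise. So we fix $\rho$ with $1<\rho<1+\gamma^{-2}$, and show that
$1+\rho\in\Sigma$.

For $G=SF^{2i+1}S$, the number $\varrho(Gx^*)$ is less than
$1+\gamma^{-2}$ and tends to it as $i\to\infty$. Fix $i$ such that it
exceeds $\rho$. Then choose $\lambda>0$ so small that
\[
 \rho<\varrho(Gx^*)-4\lambda
 \quad\text{and}\quad
 \varrho(Gx^*)+4\lambda<1+\gamma^{-2}.
\]
We take $b$ large enough for all the errors $O(\gamma^{-b})$ to be less
than $\lambda/2$. In particular,
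$|\varrho(Gux)-\varrho(Gx^*)|<\lambda/2$ for each $x\in X$ and each
non-empty $u\in\Gamma$.

For a positive matrix $D$ and a word $U\in\Gamma$, put
\[
 c_{D,U}(x,y)=q_{GU}(x)\Bigl(\frac{\rho}{D(y)}-\varrho(GUx)\Bigr).
\]
This is a pencil when $D_{11}\le D_{12}$, and
$(c_{D,U})^{u,v}=c_{Dv,Uu}$. Consider the matrices
\[
 D^*=\begin{pmatrix}\rho/2&\rho\\t/2+\lambda&t\end{pmatrix}
 \quad\text{with}\quad |t-\varrho(Gx^*)|\le2\lambda.
\]
They satisfy $\rho/D^*(y)=t+\lambda y/(1+y/2)$, and so they map
$[0,\infty]$ into $(2/3,1)$. Each pair stopped at a large level $n_1$ is
counted in $N_{n_1}(c_{D^*,I})$ for a set of $t$ of measure
$\gg e^{-n_1}$. Hence $N_{n_1}(c_{D^*,I})\gg e^{\alpha n_1}$ for some
$t$. By Proposition \ref{prop:rec} (a), there are words $U$ and $v$ such
that $c_{D^*v,U}$ is interior to $\cR$. We choose $A_0$ and $B_0$ as in
\eqref{initial}, with $R$ large.

We now construct the sequence of moves in stages, and extend $U$ on the
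right, so that $c_{D_k,U}\in\cR$ at the end of each stage. Suppose that
$k$ moves have been made, and that further moves multiply $V_k$ by a
matrix $v$. By Proposition \ref{prop:growth} (a), they replace $D_k$ by
\begin{equation}\label{error}
 D_kv(I+E)\quad\text{with}\quad\|E\|\le C_v(c_1\eta^{1/3})^{k+1},
\end{equation}
where $c_1$ is absolute and $C_v$ depends only on $v$. The effect of $E$
on the pencil is to replace $y$ by $(I+E)(y)$. In the first stage, we
perform the moves corresponding to the word $v$ found above. This leads
into $\cR$ when $R$ is large.

For a given window $h$, finitely many triples $(u,v,v')$ suffice in
Proposition \ref{prop:rec} (b), by compactness. We may also assume that
the resulting pencils stay at a fixed distance from the complement of
$\cR$. So, by \eqref{error}, a stage with $h=I$ can be performed at any
time, if $R$ is large. A stage with any other window which comes from a
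sequence of moves can be performed as soon as $k$ is large enough.

Infinitely often, we use a window of the form
\[
 h=\tp M(F^b\,G\,U_0\,F^j\,u_0),
\]
where $u_0\in\cA$ is fixed and $U_0$ is the current value of $U$. Before
using it, we perform as many stages with $h=I$ as are needed. We call
the last move of $G$ \emph{critical}. By Lemma \ref{lem:algebra} (c),
the move $T$ in $u_0$ makes $\kappa$ as large as we wish, provided that
we wait long enough. So, by Proposition \ref{prop:content}, we can
choose $j$ and the waiting times so that $m_k=\|B_k\|^{o(1)}$ along the
critical indices $k$.

The resulting sequence is admissible. Let $\xi$ and $\delta$ be given by
Proposition \ref{prop:growth}. The sets $UX$ shrink to a point
$x_\infty$, and we put $\rho^*=\varrho(Gx_\infty)$. The pencils
$c_{D_k,U}$ remain bounded while $q_{GU}$ tends to infinity. Hence
$\rho/(1-\delta)=\rho^*$, and $\delta<1/3$. The values of the critical
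moves tend to $\rho^*$. By the remarks at the start of this section, all
other moves have value at least $1+\gamma^{-2}-\lambda+o(1)>\rho^*$. So
Proposition \ref{prop:growth} (d) gives
$\liminf\log\|\uy_k\|/\log H_k=\rho^*$. By Lemma \ref{lem:formula}, the
number $\xi$ is transcendental and $\oh(\xi)=1+\rho$.
\end{proof}

\begin{proof}[Proof of the second assertion]
Note that $1+\gamma^3/3=(5+\sqrt5)/3$. Let $Y$ be an open interval whose
closure lies in $(1,\gamma^3/3)$. A move $T$ applied at $(r,z)$ has
value $(2+r-z)/(3r)$. At the point $F^iTx^*$, we have
$z\asymp\gamma^{-i}$ and $r=1/\gamma+O(\gamma^{-2i})$. So we can fix a
large $i$ such that $\rho^*=\frac43\varrho(TF^iTx^*)$ satisfies
$\sup Y<\rho^*<\gamma^3/3$. We then fix a large $b$, choose $D^*$ with
$\rho^*D^*([0,\infty])\subset Y$, and take $R$ large in \eqref{initial}.

Consider the sequences made of blocks $F^{2b+1}$ and $F^bTF^b$, chosen
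freely. At fixed times, we insert the moves $F^bTF^iTF^jTF^b$, with
$j\ge b$ tending to infinity. We take these times so sparse that the
$n$-th free block occurs after $O(n)$ moves. By Lemma
\ref{lem:algebra} (c) and Proposition \ref{prop:content}, we have
$m_k=\|B_k\|^{o(1)}$ at the last $T$ of each insertion. The values of
these moves tend to $\rho^*$, and all other values are eventually
larger. So each sequence gives a transcendental number with
$\oh=1+\rho^*D_\infty(y_\infty)$, and this lies in $1+Y$.

The two blocks give matrices $\tp M$ which map $[0,\infty]$ to disjoint
intervals. Indeed, one interval lies within $O(\gamma^{-4b})$ of
$1/\gamma$, and the other is at a distance of order $\gamma^{-2b}$ from
it. So, if two sequences first differ in a block which starts after $k$
moves, their points $y_\infty$ differ by $\gg c_2^{-k}$, for an absolute
constant $c_2$. By Proposition \ref{prop:growth} (a), their matrices
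$D_\infty$ differ by $O((c_0\eta^{1/3})^{k+1})$. For large $R$, their
exponents therefore differ by $\gg c_2^{-k}$. Thus $\Sigma\cap(1+Y)$
contains an image of $\{0,1\}^{\mathbb N}$ under a map with a H\"older
inverse, and it has positive Hausdorff dimension.
\end{proof}

\end{document}
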